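\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\re}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\rc}[1]{\langle #1\rangle}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\epi}{epi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A tight SOCP for polynomial optimization]
{A Tight Second-Order Cone Program for Polynomial Optimization:
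the Helton--Nie Conjecture Holds up to Minkowski Subtraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider minimizing polynomials of a given degree over a compact semialgebraic set.
In general, no semidefinite relaxation with a fixed feasible set is tight for all of
them, as the counterexamples to the Helton--Nie conjecture show.
We prove that the conjecture becomes true for compact sets when one Minkowski
subtraction is allowed, and that $2$-by-$2$ blocks then suffice.
For every compact convex semialgebraic set $K$, there are nonempty compact second-order
cone representable sets $P,Q$ with
\[
K+P=Q .
\]
Consequently, one second-order cone program (SOCP) gives the exact global minimum of
every objective. Its constraint matrix is fixed, and the coefficients of the objective
enter linearly. Global minimizers can be extracted as well.
No convexity, smoothness or genericity is assumed.
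The result covers the cubic-quartic regularization problem and the subproblems of
tensor methods of every order.
We also show that every continuous semialgebraic map on a compact set is the solution
map of an SOCP, and that the largest eigenvalue of a symmetric matrix is the
difference of the values of two SOCPs of polynomial size.
\end{abstract}

\maketitle

\section{Introduction}

We study exact conic formulations for the family of problems
\begin{equation}\label{eq:pop}
\mu(c):=\min_{s\in X}\ c^T\phi(s),\qquad c\in\re^m .
\end{equation}
Here $X\subseteq\re^n$ is a nonempty compact semialgebraic set, the map
$\phi:X\to\re^m$ is continuous and semialgebraic, and $c$ is the problem data.
If $\phi$ lists the monomials up to some degree, then \eqref{eq:pop} is polynomial
optimization. If $\phi$ also lists powers of $\|s\|$, then \eqref{eq:pop} includes,
after scaling, the cubic-quartic regularization (CQR) problem \cite{ZC25}
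\begin{equation}\label{eq:cqr}
\min_{s\in\re^n}\ f_0+g^Ts+\frac12s^THs+\frac\beta6\|s\|^3+\frac\sigma4\|s\|^4 .
\end{equation}
It likewise includes the subproblem of the $p$th order adaptive regularization (AR$p$)
method \cite{BGMST}, whose objective is a polynomial of degree $p$ plus
$\frac{\sigma}{p+1}\|s\|^{p+1}$.

\subsection{Motivations}

Zhou, Liu, Nie and Tang \cite{ZLNT} gave a semidefinite programming (SDP) relaxation
for \eqref{eq:cqr}. They proved that it is tight exactly when
$\|s^*\|(\beta+3\sigma\|s^*\|)\ge0$ at a global minimizer $s^*$.
The CQR problem is a substitute for the AR3 subproblem. For the latter, Zhu and Cartis
\cite{ZC26} showed that the sum-of-squares relaxation is tight under mild assumptions
when $\sigma$ is large. One would like a conic program that is exact for all data.

In the relaxation of \cite{ZLNT}, as in the moment relaxations of Lasserre
\cite{Las}, the feasible set is fixed and the data enter only the objective.
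A relaxation of this form can be tight for all $c$ only if $K=\conv\phi(X)$ is a
\emph{spectrahedral shadow}, that is, a projection of the solution set of a linear
matrix inequality. Nemirovski \cite{Nem} asked whether every convex semialgebraic set
is a spectrahedral shadow, and Helton and Nie \cite{HN09} conjectured that it is.

There are positive results for special sets. Helton and Nie \cite{HN09,HN10} treated
compact sets whose boundary is nonsingular and positively curved.
Scheiderer obtained second-order cone (SOC) representations for closed convex
semialgebraic sets in the plane \cite{Sch21}, and for compact ones with Nash-smooth,
positively curved boundary \cite{Sch25}.
In general the conjecture is false. Scheiderer \cite{Sch18} disproved it, for instance
with the cone of nonnegative ternary sextics. Later counterexamples include copositive
cones \cite{BKT} and, in a recent preprint, some hyperbolicity cones \cite{OAI}.
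SOC representability is still more restrictive. It fails for the cone of $3$-by-$3$
positive semidefinite matrices \cite{Faw}.

The tight hierarchies based on gradient ideals \cite{NDS} or Lagrange multiplier
expressions \cite{Nie19} avoid these obstructions by building the objective into the
constraint matrices. They need regularity assumptions, and the required order may depend
on the objective. We ask whether one finite program with a fixed constraint matrix can be
exact for all data.

\subsection{Contributions}

We show that such a program always exists. The main results are as follows.

\begin{enumerate}
\item[i)] For every nonempty compact convex semialgebraic set $K$, there are nonempty
compact SOC representable sets $P,Q$ with $K+P=Q$ (Theorem~\ref{thm:main}).
Their size is bounded in terms of the format of $K$ alone.

\item[ii)] For $K=\conv\phi(X)$, the optimal value of the SOCP
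\begin{equation}\label{eq:socp}
\left\{
\begin{array}{cl}
\min\limits_{y,\,t} & c^Ty+t\\
\mathit{s.t.} & y\in Q,\quad (t,c)\in\cP(P)
\end{array}\right.
\end{equation}
equals $\mu(c)$ for every $c$ (Theorem~\ref{thm:tight}).
Here $\cP(P)$ is the cone of affine functions that are nonnegative on $P$, and it is
SOC representable. The data enter only the objective and the right-hand side, and they
enter linearly. A global minimizer is read off from the difference of an optimal point
of $Q$ and one of $P$. Already for AR3 subproblems in five variables, no SDP with the
data in the objective alone is exact (Proposition~\ref{prop:ar3}).

\item[iii)] Every continuous semialgebraic map on a compact set is the solution map of
an SOCP whose right-hand side depends affinely on the argument
(Theorem~\ref{thm:solmap}).

\item[iv)] The sets $P,Q$ can have polynomial size when $K$ has no SOC representation
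at all. This happens for the set of positive semidefinite matrices of trace one
(Theorem~\ref{thm:eig}).
\end{enumerate}

The identity $K+P=Q$ says that the support function of $K$ is a difference of two SOC
representable functions. To use induction on the dimension, we prove this property for
all Lipschitz semialgebraic functions.

Several earlier ideas are related. For polytopes, identities $K+P=Q$ were studied by
Hertrich and Loho \cite{HL} as \emph{virtual extended formulations}. There, existence is
clear and the question is the size. Ahmadi and Hall \cite{AH} wrote every polynomial as
a difference of SOS-convex polynomials. Solution maps were characterized for general
convex programs in \cite{BDN}, and for the piecewise affine case in \cite{HGL}.
Our composition rule goes back to Hartman \cite{Har}, and decreasing weights are a
standard way to simulate a circuit by an objective (see \cite{FGHS}).
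The local analysis follows the approach of Lipschitz stratifications and of
Parusi\'nski's preparation theorem \cite{Par}.

Section~\ref{sc:pre} collects the background. Section~\ref{sc:calc} constructs the
basic cone programs, and Section~\ref{sc:rep} shows that they generate all Lipschitz
semialgebraic functions. Section~\ref{sc:tight} derives tightness and extracts
minimizers. Applications are in Section~\ref{sc:app}, and Section~\ref{sc:con} states
what remains open.

\section{Preliminaries}\label{sc:pre}

\subsection*{Notation}
The Euclidean norm is $\|\cdot\|$; for matrices it is the Frobenius norm.
We write $a_+=\max(a,0)$ and $[n]=\{1,\dots,n\}$. For $I\subseteq[n]$, the subvector of
$x$ indexed by $I$ is $x_I$. The \emph{format} of a semialgebraic set consists of the
ambient dimension and the number and degrees of the polynomials describing it.
The format of a function is that of its graph.

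\subsection{SOC representable sets}

A set $C$ is \emph{SOC representable} if
\[
C=\{x:\ Ax+A'y+b\in\cK\ \text{ for some } y\},
\]
where $\cK$ is a product of Lorentz cones. The \emph{size} of the representation is the
dimension of $\cK$. Each Lorentz cone can be written with $2$-by-$2$ positive
semidefinite blocks. A convex function is SOC representable if its epigraph is.
The class is closed under intersections, products, affine images and affine preimages.
For rational $\alpha$, it contains $\tau^\alpha$ ($\alpha\ge1$) and
$-\tau^\alpha$ ($0<\alpha<1$) on $\tau\ge0$; see \cite{BN}.

If $C\neq\emptyset$ is SOC representable, then so is
\[
\cP(C):=\{(t,c):\ t+c^Tx\ge0\ \text{ for all }x\in C\}.
\]
Indeed, replace $\cK$ by its smallest face that contains all feasible values of
$Ax+A'y+b$, and apply conic duality. The closure of $C$ is a slice of $\cP(\cP(C))$, so
it is SOC representable too. Each of these operations increases the size at most
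polynomially. Spectrahedral shadows are closed under the same operations.

\subsection{Real closed fields}\label{ssc:rcf}

We refer to \cite{BCR} for this subsection. All fields contain $\re$, and all extensions
are real closed unless stated otherwise. Semialgebraic sets and functions extend to
larger fields, and their first-order properties are preserved. We use the
\emph{compactness principle}: if every finite subfamily of a family of semialgebraic
sets has a common point, then the whole family has a common point in some extension.

Write $a\lesssim b$ if $|a|\le N|b|$ for some integer $N$, and $a\ll b$ if $N|a|<|b|$
for all integers $N$. Write $a\asymp b$ if $a\lesssim b\lesssim a$. For vectors, these
relations refer to the norm. An element $a$ is \emph{finite} if $a\lesssim1$ and
\emph{infinitesimal} if $a\ll1$. The finite elements form a valuation ring. Each of them
is the sum of a real number $\st(a)$ and an infinitesimal.

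Let $B$ be a real closed subfield. We call $a$ \emph{$B$-sized} if $a\asymp b$ for some
nonzero $b\in B$. For a tuple $u$, the real closure of $B(u)$ is denoted by $B\rc u$.
It consists of the values at $u$ of the semialgebraic functions defined over $B$.

Over every field, \emph{Lipschitz} means Lipschitz with a real constant.
A semialgebraic $L$-Lipschitz function $\theta$ on a subset extends to the whole space
by $\inf_y\,(\theta(y)+L\|x-y\|)$. We need the Lipschitz cell decomposition. It is due to
Kurdyka \cite{Kur}; see Paw\l ucki \cite{Paw} for arbitrary real closed fields.

\begin{theorem}[\cite{Kur,Paw}]\label{thm:cells}
Let $F$ be real closed. Every semialgebraic subset of $F^n$ is a finite union of cells.
After an orthogonal change of coordinates, which depends on the cell, each cell is a
graph or an open band:
\[
\{(\bar x,x_n):\bar x\in\bar Y,\ x_n=\theta(\bar x)\}\quad\text{or}\quad
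\{(\bar x,x_n):\bar x\in\bar Y,\ \theta_1(\bar x)<x_n<\theta_2(\bar x)\}.
\]
Here $\bar Y$ is semialgebraic, and $\theta$ and $\theta_1<\theta_2$ are Lipschitz and
semialgebraic on $\bar Y$ (the $\theta_i$ may also be $\pm\infty$). On a band, every
semialgebraic $C^1$ function whose gradient is bounded by a real number is Lipschitz.
\end{theorem}

\subsection{Nash germs}

Let $\cN_p$ be the ring of germs at $0\in\re^p$ of real analytic semialgebraic functions.
It is a Noetherian local ring, and the implicit function theorem holds for such germs.
We use the Artin--Mazur theorem \cite[Chap.~8]{BCR}: if $\varphi\in\cN_p$ and
$\varphi(0)=0$, then $\varphi$ is a component of the solution $y(Z)$, $y(0)=0$, of a
polynomial system $G(Z,y)=0$ with $\partial_yG(0,0)$ invertible.

A germ can be evaluated at any tuple $\zeta$ of infinitesimals. Let $\cN(\zeta)$ be the
ring of the resulting values. The next lemma is standard valuation theory.

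\begin{lem}\label{lem:hensel}
Let $E\supseteq\re$ be an ordered field with divisible value group, and let $E'$ be its
real closure. Let $S\subseteq E'$ be a directed union of rings $\cN(\zeta)$.
If $S$ contains the finite elements of $E$, then it contains those of $E'$.
\end{lem}

\begin{proof}
A Henselian field with residue field $\re$ and divisible value group is real closed
\cite[Sec.~4.3]{EP}. So the valuation ring $O'$ of $E'$ is the Henselization of the
valuation ring $O$ of $E$. The ring $S$ is local, and its maximal ideal consists of its
infinitesimals. It is Henselian by the implicit function theorem. The universal property
of $O'$ gives a local $O$-homomorphism $O'\to S\subseteq O'$. By uniqueness, this map is
the identity.
\end{proof}

\section{The second-order cone constructions}\label{sc:calc}

Let $\cC_n$ be the set of convex functions $\re^n\to\re$ that are Lipschitz and SOC
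representable, and let
\[
\cD_n:=\{a-b:\ a,b\in\cC_n\}.
\]
This is a vector space containing the affine functions, the norm, and the maximum and
minimum of the coordinates. The size of $a-b$ is the sum of the sizes of $a$ and $b$.
A function is called \emph{representable on} a set $E$ if it agrees on $E$ with a member
of $\cD_n$.

\begin{lem}\label{lem:reg}
Let $g$ be an SOC representable convex function that has a subgradient of norm at most
$L$ at each point of a nonempty set $E$. Then $g$ is representable on $E$.
\end{lem}

\begin{proof}
The function $\inf_y\,(g(y)+L\|x-y\|)$ is finite, convex and $L$-Lipschitz, and it equals
$g$ on $E$. Its epigraph is the closure of $\epi g+\epi(L\|\cdot\|)$.
\end{proof}

The next lemma solves a system of equations by a cone program.

\begin{lem}\label{lem:fix}
Let $a=(a_1,\dots,a_k)$ and $b=(b_1,\dots,b_k)$ have entries in $\cC_{n+k}$.
Suppose that for some norm $|y|_w=\sum_jw_j|y_j|$ with $w_j>0$,
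\begin{equation}\label{eq:contr}
|a(x,y)-a(x,y')|_w+|b(x,y)-b(x,y')|_w\le\tfrac14|y-y'|_w
\end{equation}
for all $x,y,y'$. Then the solution $y^*(x)$ of $y=a(x,y)-b(x,y)$ has entries in
$\cD_n$. Their size is linear in $k$ and in the total size of $a$ and $b$.
\end{lem}

\begin{proof}
By \eqref{eq:contr}, the solution exists, is unique and is Lipschitz in $x$.
Fix $i$. For $\lambda\in\{0,1\}$, let $V_\lambda(x)$ be the value of
\[
\left\{
\begin{array}{cl}
\min\limits_{s,t,y} & 2\sum_jw_j(s_j+t_j)+\lambda w_iy_i\\
\mathit{s.t.} & y=s-t,\quad s\ge a(x,y),\quad t\ge b(x,y).
\end{array}\right.
\]
The point with $y=y^*$, $s^*=a(x,y^*)$, $t^*=b(x,y^*)$ is feasible.
For any feasible point, put $e=|s-a(x,y)|_w+|t-b(x,y)|_w$. Then \eqref{eq:contr} gives
$|y-y^*|_w\le e+\frac14|y-y^*|_w$. Hence
\[
|y-y^*|_w\le\tfrac43e,\qquad
\sum_jw_j(s_j+t_j)\ge\sum_jw_j(s_j^*+t_j^*)+e-\tfrac13e .
\]
So $(s^*,t^*,y^*)$ is optimal for both values of $\lambda$.
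It follows that $V_0,V_1\in\cC_n$ and $w_iy_i^*=V_1-V_0$.
\end{proof}

If $a_j,b_j$ depend only on $x,y_1,\dots,y_{j-1}$, then \eqref{eq:contr} holds with
$w_j=\eps^j$ for small $\eps>0$. Therefore \emph{the classes $\cD_n$ are closed under
composition}, and sizes add up along a circuit. By Lemma~\ref{lem:reg}, $\tau^2$ is
representable on bounded sets. Hence so are products, and so are all polynomials.

\begin{lem}\label{lem:persp}
If $\varphi$ is representable on a bounded set $E$, then $(r,w)\mapsto r\varphi(w/r)$ is
representable on $\{r>0,\ w/r\in E\}$.
\end{lem}

\begin{proof}
It suffices to treat $\varphi\in\cC_p$. Homogenize a representation of $\epi\varphi$,
and express $r>0$ by $rr'\ge1$, $r,r'\ge0$. This shows that $r\varphi(w/r)$ is SOC
representable on $r>0$. If $\gamma$ is a subgradient of $\varphi$ at $\xi=w/r$, then
$(\varphi(\xi)-\gamma^T\xi,\gamma)$ is a subgradient at $(r,w)$. It is bounded for
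$\xi\in E$, so Lemma~\ref{lem:reg} applies.
\end{proof}

\begin{lem}\label{lem:nash}
Every $\varphi\in\cN_p$ is representable on a neighborhood of $0$.
\end{lem}

\begin{proof}
We may assume $\varphi(0)=0$. Write the Artin--Mazur system as
$y=MZ+\sum_{j\ge2}G_j(Z,y)$, where $M$ is a matrix and $G_j$ is homogeneous of degree
$j$. The function $y(\eps Z)/\eps$ solves
\[
y=MZ+\sum_{j\ge2}\eps^{j-1}G_j(Z,y).
\]
For $\|Z\|\le1$ and small $\eps$, its graph stays in a fixed ball. Replace the entries of
each $G_j$ by members of $\cD$ that agree with them on this ball. For small $\eps$ the
new system satisfies \eqref{eq:contr}, and Lemma~\ref{lem:fix} applies.
\end{proof}

We need one more function. It has a factor that is not Lipschitz.

\begin{lem}\label{lem:gate}
For rational $\alpha\in(0,1)$, the function $\eta^2\tau^\alpha$ is representable on
\[
E_\alpha:=\{(\eta,\tau)\in(0,1]^2:\ \eta^2\le\tau^{1-\alpha}\}.
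\]
\end{lem}

\begin{proof}
The function $g=\eta^2/(1+\tau^\alpha)$ is convex and SOC representable for $\tau\ge0$.
Indeed, $g\le t$ means that $t\ge0$ and $\eta^2\le tw$ for some $w\in[0,1+\tau^\alpha]$.
On $E_\alpha$ we have $|\partial_\eta g|\le2$ and
$|\partial_\tau g|\le\eta^2\tau^{\alpha-1}\le1$, so $g$ is representable there.
Finally,
\[
\eta^2\tau^\alpha=g\cdot q(\eta^2/g),\qquad q(w)=w^2-w,\qquad \eta^2/g\in[1,2].
\]
The claim follows from Lemma~\ref{lem:persp} and composition.
\end{proof}

\section{Completeness of the constructions}\label{sc:rep}

This section shows that $\cD_n$ contains every Lipschitz semialgebraic function $f$.
We first represent $f$ at a single point $x$ with coordinates in an extension field.
To do this, we adjoin the coordinates of $x$ from the coarsest scale to the finest.
Compactness then gives finitely many formulas, which we glue together.

To get a uniform size bound, we work over a real closed field $F\supseteq\re$ and define
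$\cC_n,\cD_n$ over $F$ as before. The real functions of Section~\ref{sc:calc} extend to
$F$. Closure under composition holds over $F$ with the same proof.
A reader who wants only existence may take $F=\re$.

We begin with the two kinds of field extensions that occur. Let $B$ be real closed.

\begin{lem}\label{lem:mono}
Let $u>0$ be not $B$-sized. Every finite element of $B\rc u$ equals $\varphi(\zeta)$,
where $\varphi$ is a Nash germ and each $\zeta_l$ is a positive infinitesimal of the form
$c_lu^{\beta_l}$, with $c_l\in B$ and $\beta_l\in\mathbb Q$. Every nonzero element equals
$cu^\beta\varphi(\zeta)$, with $c\in B$, $\beta\in\mathbb Q$ and $\varphi(0)\ne0$.
\end{lem}

\begin{proof}
Let $E$ be generated over $B$ by the rational powers of $u$. Nonzero monomials
$cu^\beta$ with different exponents have different valuations. After factoring out the
largest terms of the numerator and denominator, each nonzero element of $E$ becomes
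$cu^\beta\varphi(\zeta)$ with $\varphi(0)=1$. So the value group of $E$ is divisible.
If the element is finite, then either $cu^\beta$ is infinitesimal, or $\beta=0$ and $c$
is a real number plus an infinitesimal of $B$. Now apply Lemma~\ref{lem:hensel}.
\end{proof}

For the second kind, let $u$ be a $k$-tuple and let $\cT$ be a nonempty set of positive
elements of $B$. Suppose that for each $t\in\cT$ there are $t'\in\cT$ and $b\in B^k$ with
\begin{equation}\label{eq:chart}
t'\ll t,\qquad u-b\ll t .
\end{equation}
We call such a pair $(b,t)$ a \emph{chart}. The \emph{halo} of $u$ consists of the points
$u'$, in all extensions, with $u'-u\ll t$ for every $t\in\cT$. It is convex.

\begin{lem}\label{lem:limit}
Assume that every point of the halo of $u$ is algebraically independent over $B$.
Below, $\varphi$ is a Nash germ, $\zeta$ is a tuple of infinitesimals of $B$, and
$\xi=(u-b)/t$ for some chart $(b,t)$.
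\begin{enumerate}
\item[(i)] Every nonzero element of $B\rc u$ equals $c\,\varphi(\zeta,\xi)$, with
$c\in B$ and $\varphi(0)\ne0$.
\item[(ii)] Let $G$ be a Lipschitz function that is semialgebraic over $B$, with $u$ in
its domain. Then $G(u)=G(b)+t\,\varphi(\zeta,\xi)$.
\end{enumerate}
\end{lem}

\begin{proof}
Polynomials over $B$ have constant sign on the halo. So a semialgebraic set $Y$ over $B$
that contains $u$ contains the halo. The halo is the intersection of the balls
$\|U-b\|\le t$ over all charts. By compactness, $Y$ contains one of these balls.
Thus, for every chart with $t$ small enough,
\begin{equation}\label{eq:deep}
b+t\Xi\in Y\quad\text{for all finite }\Xi .
\end{equation}
If $(b_0,t_0)$ is another chart and $t\ll t_0$, then
\begin{equation}\label{eq:change}
\frac{b+t\Xi-b_0}{t_0}=\frac{b-b_0}{t_0}+\frac t{t_0}\,\Xi ,
\end{equation}
and both coefficients on the right are infinitesimals of $B$.
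Hence the rings $\cN(\zeta,\xi)$ form a directed family.

(i) Let $q\in B[U]$ be nonzero. By \eqref{eq:deep}, choose a chart such that $q$ and its
nonzero partial derivatives of all orders have no zero $b+t\Xi$ with $\Xi$ finite.
Write $q(b+t\Xi)=c\,\tilde q(\Xi)$, where the largest coefficient of $\tilde q$ has
absolute value one. If the real polynomial $\st\tilde q$ were not constant, one of its
derivatives would be a nonconstant affine function. The same derivative of $\tilde q$
would then change sign between two real points, which is impossible.
So $q(u)=c\,\varphi(\zeta,\xi)$ with $\varphi(0)\neq0$, and the same holds for quotients.
In particular $B(u)$ has the value group of $B$. Apply Lemma~\ref{lem:hensel} to $B(u)$.

(ii) By (i), $G(u)=c_0\varphi_0(\zeta^0,(u-b_0)/t_0)$, where $c_0=0$ is allowed.
This identity is a semialgebraic condition on $u$. By \eqref{eq:deep} and
\eqref{eq:change}, there are a chart $(b,t)$ and a Nash germ $\psi(Z,\Xi)$ with
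\[
G(b+t\Xi)-G(b)=c_0\,\psi(\zeta,\Xi)
\]
for all $\Xi$ in a ball of real radius about $0$.
Expand $\psi=\sum_\gamma\psi_\gamma(Z)\Xi^\gamma$. The ideal generated by the
$\psi_\gamma$ is generated by finitely many of them, say $\psi_1,\dots,\psi_q$.
By Krull's intersection theorem, $\psi=\sum_j\psi_j(Z)\chi_j(Z,\Xi)$ with Nash germs
$\chi_j$. If all $\psi_j(\zeta)$ vanish, we are done.

Otherwise let $c$ be the one of largest absolute value. The ratios $\psi_j(\zeta)/c$ are
finite. So $\psi(\zeta,\Xi)=c\,\chi(\zeta',\Xi)$ for a Nash germ $\chi$ and a longer tuple
$\zeta'$ of infinitesimals of $B$. One Taylor coefficient of $\chi(\zeta',\cdot)$ equals
one. Hence $\chi(0,\Xi)\ne0$ at some small real point $\Xi$. The Lipschitz property at
this point gives $c_0c\lesssim t$. Therefore
$G(u)-G(b)=t\cdot(c_0c/t)\chi(\zeta',\xi)$ has the required form.
\end{proof}

\begin{prop}\label{prop:local}
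Assume that all Lipschitz semialgebraic functions over $F$ in fewer than $n$ variables
belong to $\cD$. Let $f:F^n\to F$ be Lipschitz and semialgebraic, and let $x$ be an
$n$-tuple in an extension of $F$. Then $f(x)$ belongs to
\[
\cD(x):=\{h(x):\ h\in\cD_n\}.
\]
\end{prop}

\begin{proof}
If $x$ is algebraically dependent over $F$, then it lies on a graph as in
Theorem~\ref{thm:cells}. Then $f(x)=f(\bar x,\theta(\bar x))$ and the assumption applies.
So let $x$ be algebraically independent. Every element of $F\rc x$ is then the value of a
function that is smooth near $x$, and so it has a gradient $\nabla$.

For a proper subset $I\subset[n]$, put $B=F\rc{x_I}$. We use two rules.
\begin{enumerate}
\item[(R1)] If $c\in B$ and $z\in B^n$ have finite gradients, then $c$ and $f(z)$ belong
to $\cD(x)$.
\item[(R2)] Let a real function $\varphi$ be representable on a bounded semialgebraic set
$E$. If $r>0$, $\xi\in E$, and $r,r\xi_1,\dots,r\xi_p\in\cD(x)$, then
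$r\varphi(\xi)\in\cD(x)$.
\end{enumerate}
For (R1), Theorem~\ref{thm:cells} shows that $c$ and $z$ are values of Lipschitz functions
of $x_I$, and so is $f(z)$. Rule (R2) is Lemma~\ref{lem:persp} and composition. Applied to
a product, it gives $ab/r\in\cD(x)$ whenever $a,b,r\in\cD(x)$, $r>0$ and $a,b\lesssim r$.

Let $z\in B^n$ satisfy $z_I=x_I$ and have a finite gradient. A \emph{radius} of a nonzero
$c\in B$ is a positive $r\in B$ with
\begin{equation}\label{eq:radius}
x-z\ll r,\qquad \nabla r\lesssim1,\qquad r\,\nabla c\lesssim c .
\end{equation}
Call $(I,z)$ \emph{adapted} if $I=\emptyset$ or every nonzero $c\in B$ has a radius.
For an adapted pair,
\begin{equation}\label{eq:slow}
\|x-z\|\,\nabla c\lesssim c\quad\text{for all }c\in B .
\end{equation}
Applying this to $c-z_j$ gives a further rule.
\begin{enumerate}
\item[(R3)] An element $c\in B$ has a finite gradient if $c\lesssim x-z$, or if
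$c-x_j\lesssim x-z$ for some $j$.
\end{enumerate}
The pair $(\emptyset,0)$ is adapted. Given an adapted pair, we either find one with a
larger proper index set or prove $f(x)\in\cD(x)$. This suffices.

\medskip\noindent
\emph{Case 1: $\|x-\tilde z\|$ is not $B$-sized for some $\tilde z\in B^n$.}
No $z'\in B^n$ satisfies $x-z'\ll x-\tilde z$, since that would give
$x-\tilde z\asymp z'-\tilde z$. So $x-\tilde z\lesssim x-z$, and we may assume
$\tilde z_I=x_I$. By (R3) we may replace $z$ by $\tilde z$.
Choose $i\notin I$ with $u:=|x_i-z_i|\asymp x-z$. Then $u$ has a finite gradient.

Suppose $I'=I\cup\{i\}$ is proper. Its field is $B\rc u$.
Put $z'=z+u\st((x-z)/u)$. Then $z'_{I'}=x_{I'}$, the gradient of $z'$ is finite, and
$x-z'\ll u$. Differentiating the formula of Lemma~\ref{lem:mono} and using
\eqref{eq:slow}, we get $u\nabla c\lesssim c$ for all $c\in B\rc u$.
So $(I',z')$ is adapted, with $u$ as a radius.

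Suppose now $I\cup\{i\}=[n]$. By (R1), $u$ and $f(z)$ lie in $\cD(x)$.
Since $f$ is Lipschitz, Lemma~\ref{lem:mono} gives
\[
f(x)=f(z)+u\,\varphi(\zeta).
\]
By Lemma~\ref{lem:nash} and (R2), it suffices to show that each $\zeta_l$ lies in
\[
\cM:=\{\omega\ \text{finite}:\ u\omega\in\cD(x)\}.
\]
This set is a ring, because $u\omega\omega'=(u\omega)(u\omega')/u$.
It contains every finite $\omega\in B$. For $I=\emptyset$ this is clear. Otherwise let $r$
be a radius of $\omega\neq0$. Then $r$ and $r\omega$ lie in $\cD(x)$ by (R1), and
$u\omega=u\cdot(r\omega)/r$.

Each $\zeta_l\notin B$ is a positive integer power of an element $\omega$ of one of the
following two forms, where $N\ge2$ and $0<c\in B$.
\begin{itemize}
\item $\omega=(u/c)^{1/N}$ with $u\ll c$. If $I=\emptyset$, put $r'=c$. Otherwise put
$r'=\min(r,c)$, where $r$ is a radius of $c$. Then $u\ll r'$, and $r'$ has a finite
gradient by \eqref{eq:radius}. Rule (R2) for $\tau^{1+1/N}$ on $[0,1]$ gives
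$r'(u/r')^{1+1/N}\in\cD(x)$. This says $(u/r')^{1/N}\in\cM$.
Multiplying by the finite element $(r'/c)^{1/N}\in B$, we get $\omega\in\cM$.

\item $\omega=(c/u)^{1/N}$ with $c\ll u$. Put $\alpha=1-1/N$, so that
$u\omega=c^{1-\alpha}u^\alpha$. If $I=\emptyset$, then $c$ is a constant, and
$u\omega=c\,\chi(u/c)$ for a function $\chi\in\cD_1$ equal to $\tau^\alpha$ on
$[1,\infty)$. This rescaling preserves $\cD_1$. If $I\neq\emptyset$, let $r$ be a radius
of $c$ and put
\[
\eta=(c/r)^{(1-\alpha)/2},\qquad \tau=u/r .
\]
Then $(\eta,\tau)\in E_\alpha$, and $r\eta\in B$ has a finite gradient by
\eqref{eq:radius}. Lemma~\ref{lem:gate} and (R2) give
$u\omega=r\eta^2\tau^\alpha\in\cD(x)$.
\end{itemize}
Thus $f(x)\in\cD(x)$.

\medskip\noindent
\emph{Case 2: $\|x-\tilde z\|$ is $B$-sized for all $\tilde z\in B^n$.}
Let $\cT$ consist of the positive $t\in B$ such that $t\lesssim x-z$ and
$t\asymp x-\tilde z$ for some $\tilde z\in B^n$. The point
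$\tilde z+t\st((x-\tilde z)/t)$ is at distance $\ll t$ from $x$.
So \eqref{eq:chart} holds for every subvector of $x$. Put $J=[n]\setminus I$.
The halo of $x_J$ contains no point with coordinates in $B$. Choose a point $a$ in this
halo whose transcendence degree $k\ge1$ over $B$ is smallest.

The Zariski closure of $a$ over $B$ is smooth of dimension $k$ at $a$. Let $J'\subseteq J$
index a $k$-by-$k$ minor of largest absolute value of a basis of its tangent space.
By Cramer's rule, $a$ lies on the graph of a smooth map $\theta$ of the coordinates in
$J'$ whose partial derivatives are bounded by one. The map is semialgebraic over $B$, and
its domain $U$ is open.

Put $u=x_{J'}$. We claim that $U$ contains the halo of $u$. If not, follow a segment in
the halo from $a_{J'}$ to its first point outside $U$. The graph of $\theta$ has a limit
there, and this limit lies in the halo of $x_J$. It also lies in the frontier of the
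graph, which has dimension less than $k$. This contradicts the choice of $a$.
Hence $(u',\theta(u'))$ is in the halo of $x_J$ for every $u'$ in the halo of $u$.
By the minimality of $k$, every such $u'$ is algebraically independent over $B$.
So Lemma~\ref{lem:limit} applies to $u$.

In the notation of that lemma, $b$, $t$ and $t\zeta_l$ have finite gradients by (R3).
Also $t\nabla\xi\lesssim1$, and $t\nabla\zeta\lesssim1$ by \eqref{eq:slow}.

Suppose $I'=I\cup J'$ is proper. Its field is $B\rc u$. Put $z'=(x_I,u,\theta(u))$.
Then $x-z'\ll t$ for all $t\in\cT$. The map $\theta$ is Lipschitz on a ball containing
$u$. By Lemma~\ref{lem:limit}(ii), each entry of $\theta(u)$ has the form
$\theta_j(b)+t\varphi(\zeta,\xi)$. Here $\theta_j(b)-x_j\lesssim t$, so (R3) shows that
$z'$ has a finite gradient. By Lemma~\ref{lem:limit}(i) and \eqref{eq:slow}, every
nonzero $c\in B\rc u$ satisfies $t\nabla c\lesssim c$ for some $t\in\cT$.
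This $t$ is a radius of $c$, so $(I',z')$ is adapted.

Suppose finally $J'=J$. Lemma~\ref{lem:limit}(ii) for $G=f(x_I,\cdot)$ gives
\[
f(x)=f(x_I,b)+t\,\varphi(\zeta,\xi).
\]
By (R1), the elements $f(x_I,b)$, $t$, $t\zeta_l$ and the entries of $t\xi=u-b$ lie in
$\cD(x)$. So $f(x)\in\cD(x)$ by Lemma~\ref{lem:nash} and (R2).
\end{proof}

\begin{theorem}\label{thm:rep}
A function $f:\re^n\to\re$ belongs to $\cD_n$ if and only if it is Lipschitz and
semialgebraic. In that case, its size is bounded in terms of its format.
\end{theorem}

\begin{proof}
Members of $\cD_n$ are clearly Lipschitz and semialgebraic. We prove the converse over
every $F$ by induction on $n$. The case $n=0$ is trivial.

By Proposition~\ref{prop:local}, the sets $\{f\ne h\}$ with $h\in\cD_n$ have no common
point in any extension. By compactness and Theorem~\ref{thm:cells}, $F^n$ is a finite
union of nonempty cells $Y_j$ such that $f=h_j$ on $Y_j$, with $h_j\in\cD_n$.
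In the coordinates of $Y_j$, extend $\theta_1,\theta_2$ to Lipschitz functions on
$F^{n-1}$ and put
\[
d_j(x)=\dist(\bar x,\bar Y_j)+(\theta_1(\bar x)-x_n)_++(x_n-\theta_2(\bar x))_+ .
\]
For a graph, take $\theta_1=\theta_2=\theta$. Terms with infinite $\theta_i$ are omitted.
By induction $d_j\in\cD_n$. It vanishes on $Y_j$. Since the $\theta_i$ are Lipschitz,
$\dist(\cdot,Y_j)$ is at most a real multiple of $d_j$. The function $f-h_j$ is Lipschitz
and vanishes on $Y_j$. So for a large real number $L$ we have $f\le h_j+Ld_j$, with
equality on $Y_j$. Therefore
\[
f=\min_j\,(h_j+Ld_j)\in\cD_n .
\]

For the size bound, suppose that real functions $f_1,f_2,\dots$ of one format need sizes
tending to infinity. Scale them to be $1$-Lipschitz. Their ultraproduct is a
$1$-Lipschitz semialgebraic function over an ultrapower $F$ of $\re$. So it is a
difference of two $N$-Lipschitz SOC representable functions of size at most $N$, for some
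integer $N$. This is a first-order property. By \L o\'s's theorem it holds for infinitely
many $f_i$, a contradiction.
\end{proof}

\section{Tightness and extracting minimizers}\label{sc:tight}

From now on the field is $\re$. Let $h_C(c)=\sup_{y\in C}c^Ty$ be the support function of
a set $C$.

\begin{theorem}\label{thm:main}
For every nonempty compact convex semialgebraic set $K\subseteq\re^m$, there are nonempty
compact SOC representable sets $P,Q\subseteq\re^m$ with $K+P=Q$.
Their sizes are bounded in terms of the format of $K$.
\end{theorem}

\begin{proof}
The function $h_K$ is Lipschitz and semialgebraic, and its format is bounded in terms of
that of $K$. By Theorem~\ref{thm:rep}, $h_K=a-b$ with $a,b\in\cC_m$.
Let $Q$ be the closure of the set of slopes of the affine minorants of $a$.
That set is a projection of a slice of $\cP(\epi a)$, so $Q$ is SOC representable.
It is nonempty and compact because $a$ is convex and Lipschitz.
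By \cite[Theorem~13.3]{Roc},
\[
h_Q(c)=\lim_{\tau\to\infty}a(\tau c)/\tau .
\]
Define $P$ from $b$ in the same way. Since $h_K$ is positively homogeneous, we get
$h_K=h_Q-h_P$. This means $K+P=Q$.
\end{proof}

\begin{theorem}\label{thm:tight}
Let $P,Q$ be given by Theorem~\ref{thm:main} for $K=\conv\phi(X)$.
For every $c\in\re^m$, the following hold.
\begin{enumerate}
\item[(i)] The SOCP \eqref{eq:socp} attains its optimal value, which equals $\mu(c)$.
\item[(ii)] Let $y^P$ and $y^Q$ be the lexicographically smallest minimizers of $c^Ty$
over $P$ and over $Q$. Then $y^Q-y^P=\phi(s^*)$ for a global minimizer $s^*$ of
\eqref{eq:pop}.
\end{enumerate}
\end{theorem}

\begin{proof}
The smallest feasible $t$ in \eqref{eq:socp} is $-\min_Pc^Ty$. So the optimal value is
\[
\min_Qc^Ty-\min_Pc^Ty=\min_Kc^Ty=\mu(c).
\]
The lexicographic order on $(c^Ty,y_1,\dots,y_m)$ is compatible with addition.
Hence $y^Q-y^P$ is the smallest point of $K$ in this order. It is an extreme point of
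$K$, so it belongs to $\phi(X)$.
\end{proof}

\begin{rmk}
If $s_1,\dots,s_n$ are among the entries of $\phi$, then $s^*$ is a subvector of
$y^Q-y^P$. For $c$ outside a semialgebraic set of dimension less than $m$, the minimizers
over $P$ and $Q$ are unique and no tie-breaking is needed.
If $X$ and $\phi$ are defined over $\mathbb Q$, then $P$ and $Q$ can be computed, with real
algebraic coefficients. One tries each size in turn and applies quantifier elimination.
\end{rmk}

When the constraints also depend on the data, optimal values and minimizers need not be
Lipschitz. They can still be read off from an SOCP as long as they are continuous.

\begin{theorem}\label{thm:solmap}
Let $\psi:Y\to\re^m$ be semialgebraic, where $Y\subseteq\re^n$. Assume that $\psi$ is
Lipschitz, or that $Y$ is compact and $\psi$ is continuous. Then there is an SOC
representable set $C$ such that, for each $x\in Y$, the problem
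\[
\min_{y,\,v}\ \{v:\ (x,y,v)\in C\}
\]
has a unique solution, and this solution has $y=\psi(x)$.
\end{theorem}

\begin{proof}
By adding objectives, it suffices to treat $m=1$. If $\psi$ is Lipschitz, extend it and
write $\psi=a-b$ by Theorem~\ref{thm:rep}. Then minimize $s+t$ subject to $s\ge a(x)$,
$t\ge b(x)$ and $y=s-t$.

In the continuous case, we first show that
\begin{equation}\label{eq:roots}
\psi=\sum_j\gamma_jh_j^{1/N_j}\quad\text{on }Y,
\end{equation}
with $\gamma_j\in\re$, positive integers $N_j$, and Lipschitz semialgebraic $h_j\ge0$ on
$\re^n$. We use induction on $\dim Y$, starting from the empty set. By stratification,
there is a closed semialgebraic $Z\subseteq Y$ of smaller dimension such that $\psi$ is
locally Lipschitz on $Y\setminus Z$. Take a representation \eqref{eq:roots} on $Z$, and add
$\dist(\cdot,Z)$ to each $h_j$. The resulting sum is locally Lipschitz off $Z$.
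Let $e$ be $\psi$ minus this sum. It is continuous, vanishes on $Z$, and is locally
Lipschitz on $Y\setminus Z$. By compactness,
\[
\Lambda(\tau)=\sup\Big\{\frac{|e(x)-e(x')|}{\|x-x'\|}:\ x,x'\in Y,\ x\ne x',\
|e(x)|\ge\tau\Big\}
\]
is finite for $0<\tau\le\max|e|$. It is semialgebraic, so $\tau^{N-1}\Lambda(\tau)$ is
bounded for some $N$. If $e_+(x')\le e_+(x)=\tau$ and $\tau>0$, then
\[
e_+(x)^N-e_+(x')^N\le N\tau^{N-1}\Lambda(\tau)\|x-x'\| .
\]
So $e_+^N$ is Lipschitz on $Y$, and likewise $(-e)_+^N$. This proves \eqref{eq:roots}.

Scale so that $h_j\le1$ on $Y$, and write $h_j=a_j-b_j$ by Theorem~\ref{thm:rep}.
Consider
\[
\left\{
\begin{array}{cl}
\min & \sum_j\,(v_j+3s_j+3t_j)\\
\mathit{s.t.} & s_j\ge a_j(x),\quad t_j\ge b_j(x),\quad w_j=s_j-t_j\le1,\\
& y_j\ge0,\quad v_j\ge0,\quad y_j^{N_j}\le w_j,\quad w_j^2\le y_jv_j,\quad
y=\sum_j\gamma_jy_j .
\end{array}\right.
\]
For fixed $w_j\in[0,1]$, the only optimal choice is $y_j=w_j^{1/N_j}$ and
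$v_j=w_j^{2-1/N_j}$. The last function is $2$-Lipschitz on $[0,1]$. So any slack in $s_j$
or $t_j$ strictly increases the objective. Hence $w_j=h_j(x)$ and $y=\psi(x)$.
\end{proof}

For instance, the metric projection onto a closed convex semialgebraic set is Lipschitz.
So the projection onto a copositive cone, or onto a cone of nonnegative forms, is the
solution map of one SOCP.

\section{Applications}\label{sc:app}

\subsection{Regularized Taylor models}

\begin{Example}
Let $X$ be the unit ball. Let $\phi$ list the monomials of degree at most two, together
with $\|s\|^3$ and $\|s\|^4$. Suppose \eqref{eq:cqr} has a global minimizer of norm at most
$R$. The substitution $s=Rs'$ turns \eqref{eq:cqr} into \eqref{eq:pop}.
So Theorem~\ref{thm:tight} gives its minimum and a minimizer, whatever the sign of
$\beta+3\sigma\|s^*\|$. The sets $P,Q$ depend only on $n$.

For the AR$p$ subproblem, let $\phi$ list the monomials of degree at most $p$ and
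$\|s\|^{p+1}$. One may take $R=1+(p+1)\kappa/\sigma$, where $\kappa$ is the sum of the
absolute values of the coefficients of the Taylor polynomial. The sets $P,Q$ depend only
on $n$ and $p$.
\end{Example}

The following consequence of \cite{Sch18} shows that the subtraction is necessary for
AR3, even if semidefinite blocks of any size are allowed.

\begin{prop}\label{prop:ar3}
Let $n\ge5$, and let $\phi$ list the monomials of degree at most three and then
$\|s\|^4$. There is no spectrahedral shadow $S$ such that
$\inf_{y\in S}c^Ty=\min_{s\in\re^n}c^T\phi(s)$ for all $c$ with positive last entry.
\end{prop}

\begin{proof}
Identify $(s_1,\dots,s_5)$ isometrically with a symmetric $3$-by-$3$ matrix $A$ of trace
zero. Let $c_0^T\phi(s)=\|s\|^4-\tr A^3$. Its set $Z$ of minimizers is given by $s_i=0$
for $i>5$ and
\[
A=\rho\,(ww^T-I_3/3),\qquad w\in\re^3,\quad \|w\|=1,
\]
for a constant $\rho>0$. Suppose $S$ exists. The minimizers of $c_0^Ty$ over the closure
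of $S$ form the superdifferential of the optimal value at $c_0$. By Danskin's theorem,
this set is $\conv\phi(Z)$. So $\conv\phi(Z)$ and $\cP(\conv\phi(Z))$ are spectrahedral
shadows. On $Z$, the affine functions of $\phi(s)$ are exactly the sextic forms in $w$.
Hence the cone of nonnegative ternary sextics is a spectrahedral shadow.
Scheiderer \cite{Sch18} proved that it is not.
\end{proof}

\subsection{The largest eigenvalue}

The support function of
\[
\Delta_n=\{H\in\re^{n\times n}:\ H=H^T,\ H\succeq0,\ \tr H=1\}
\]
on symmetric matrices is $\lambda_{\max}$. For $n\ge3$ this set has no SOC representation
\cite{Faw}. The next proof combines spectral splitting by the matrix sign function
\cite{Hig} with a median version of the averaging trick of \cite{DGP}.

\begin{theorem}\label{thm:eig}
The function $\lambda_{\max}$ on symmetric $n$-by-$n$ matrices belongs to $\cD$ with size
$n^{O(1)}$. Hence $\Delta_n+P=Q$ for nonempty compact SOC representable sets $P,Q$ of size
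$n^{O(1)}$.
\end{theorem}

\begin{proof}
Put $M=2n^2+1$, $\delta=1/(7nM)$ and $\theta_j=3j\delta$ for $j\in[M]$.
Fix one threshold $\theta=\theta_j$. Let $Y\ne0$ be symmetric with trace zero. Then
$\lambda_{\max}(Y)\ge\|Y\|/(2n)>\theta\|Y\|$. Let $\Pi\neq0$ be the spectral projector for
the eigenvalues above $\theta\|Y\|$, and define
\[
\nu(Y)=\frac{\tr(Y\Pi)}{\tr\Pi},\qquad \Psi(Y)=(Y-\nu(Y)I_n)\Pi,
\qquad \nu(0)=0,\quad\Psi(0)=0 .
\]
Call $Y$ \emph{separated} if $Y=0$ or no eigenvalue of $Y/\|Y\|$ is within $\delta$ of
$\theta$.

We claim that $\nu$ and $\Psi$ are representable on the separated matrices with size
$n^{O(1)}$. Both are positively homogeneous. By Lemma~\ref{lem:persp} and continuity at
$0$, it suffices to treat $\|Y\|=1$. Start from $A=(Y-\theta I_n)/2$, whose eigenvalues
have absolute values in $[\delta/2,1]$, and iterate $A\leftarrow(3A-A^3)/2$. This preserves
the signs of the eigenvalues and keeps them in $[-1,1]$. For any fixed $q$, after
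$O(\log n)$ steps the matrix $E=I_n-A^2$ has norm at most $n^{-q}$.
The matrix $W=(I_n-E)^{-1/2}-I_n$ satisfies $\|W\|\le\|E\|$ and
\[
W=\tfrac12\,(E-W^2+2WE+W^2E).
\]
This system has $n^{O(1)}$ terms with bounded coefficients. So the proof of
Lemma~\ref{lem:nash} applies with $1/\eps=n^{O(1)}$ and size $n^{O(1)}$. Finally,
$\Pi=\frac12(I_n+A(I_n+W))$, and $1/\tau$ is representable on $[1,\infty)$.
Since sizes add up along a circuit, the claim follows.

Let $H$ have eigenvalues $\lambda_1\ge\dots\ge\lambda_n$, and let $\bar\lambda_k$ be the
mean of the first $k$. Start from $\ell=\bar\lambda_n=(\tr H)/n$ and $Y=H-\ell I_n$.
Apply the update
\[
(\ell,Y)\leftarrow(\ell+\nu(Y),\Psi(Y))
\]
$n$ times. At each stage there is a $k$ such that $\ell=\bar\lambda_k$, and the eigenvalues
of $Y$ are $\lambda_i-\bar\lambda_k$ for $i\le k$, together with zeros. While $Y\ne0$, the
index $k$ strictly decreases. So the process ends with $Y=0$ and $\ell=\lambda_1$.

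Replace $\nu$ and $\Psi$ by their representations. The final $\ell$ becomes a function
$\ell_j\in\cD$ of size $n^{O(1)}$. It equals $\lambda_{\max}(H)$ whenever all the matrices
$Y$ above are separated for $\theta_j$. For fixed $H$, the nonzero eigenvalues of the
matrices $Y/\|Y\|$ lie in a set of at most $n^2$ numbers that does not depend on $j$.
Each of these numbers is within $\delta$ of at most one threshold, and $0$ is within
$\delta$ of none. So more than half of the $\ell_j(H)$ equal $\lambda_{\max}(H)$.
Therefore $\lambda_{\max}$ is their median, which is computed by $O(M^2)$ maxima and minima.
The last statement follows from the proof of Theorem~\ref{thm:main}.
\end{proof}

\section{Conclusions}\label{sc:con}

Every compact convex semialgebraic set is a Minkowski difference of two SOC representable
sets. So the counterexamples to the Helton--Nie conjecture rule out tight relaxations with
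a fixed feasible set, but they do not rule out exact conic programs with a fixed
constraint matrix. Such programs exist for polynomial optimization over every compact
semialgebraic set, and for all CQR and AR$p$ subproblems.

The general result is an existence theorem. Our size bound comes from compactness and is
not explicit. Since the AR3 subproblem is NP-hard, efficiently solvable programs of
polynomial size should not be expected in general. Theorem~\ref{thm:eig} shows that
polynomial size is possible for a set with no SOC representation. It remains to find an
explicit bound in Theorem~\ref{thm:main}, and to decide whether $P$ and $Q$ can have
polynomial size for every compact spectrahedron.

\end{document}
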